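# The random singlet phase of critical chiral strips

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shapiro proved that a disordered chiral strip is localized at zero energy unless a zero-energy Lyapunov exponent vanishes. We determine what happens when one does, that is, at the topological phase transition. For every width and arbitrarily weak disorder, the low-energy states are the random singlets of Fisher's strong-disorder renormalization group. We deduce the Refael–Moore law $\frac{\ln 2}{3}\ln L+O(1)$ for the mean entanglement entropy, a summed form of Fisher's inverse-square law with its universal amplitude, and the Dyson singularity. For bounded regular disorder we also obtain the exact asymptotics of quantum transport: the time-averaged mean square displacement is asymptotic to $\frac{7}{90}\sigma^{-2}\ln^2t$.

## 1. Introduction

### The model

On $\ell^2(\mathbb Z;\mathbb C^N)$ consider
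$$(H\psi)_x=T_{x+1}^*\psi_{x+1}+T_x\psi_{x-1},\qquad T_x\in \mathrm{GL}_N(\mathbb K),\quad \mathbb K=\mathbb R\text{ or }\mathbb C .$$
Solutions of $H\psi=0$ satisfy $\psi_{2n}=M_n\psi_{2n-2}$, where $M_n=-(T_{2n}^*)^{-1}T_{2n-1}$. Let $\xi_1\ge\dots\ge\xi_N$ be the Lyapunov exponents of $(M_n)$. We assume throughout:

- **(A1)** The pairs $(T_{2n-1},T_{2n})$ are i.i.d., and $\mathbb E\|T_x^{\pm1}\|^p<\infty$ for some $p>0$.
- **(A2)** Either the support of the law of $M_1$ has nonempty interior in $\mathrm{GL}_N(\mathbb K)$, or $N=1$ and $|M_1|$ is not a.s. constant.
- **(A3)** The model is critical: $\xi_k=0$ for some $k$.

Shapiro's assumptions [Sh] imply (A1) and (A2). Condition (A3) is exactly the case excluded from his zero-energy localization theorem, and it is where the topological index of [GS] jumps.

At criticality the logarithm of the $k$-th zero-energy solution diffuses. Its variance per site, $\sigma^2>0$, is defined in Lemma 3. For $N=1$ it is $\sigma^2=\frac12\operatorname{Var}\ln|T_1/T_2|$.

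By Carleman's criterion, $H$ is a.s. essentially self-adjoint on finitely supported vectors. Its kernel is a.s. trivial, because the expected dimension is at most $2N$ and, by stationarity, is $0$ or $\infty$. Put
$$P=1_{(-\infty,0)}(H),\qquad Q=\operatorname{sgn}H=1-2P,\qquad \Pi_h=1_{[-e^{-h},e^{-h}]}(H).$$
We write $A(x,y)$ for the $N\times N$ blocks of an operator, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms, and $\overline{f(x)}=\frac12\mathbb E[f(0)+f(1)]$.

The Rényi entanglement entropy of $L$ sites in the fermionic ground state is
$$S_\alpha(L)=\operatorname{tr}g_\alpha(1_{[1,L]}P1_{[1,L]}),\qquad g_\alpha(\lambda)=\frac{\ln(\lambda^\alpha+(1-\lambda)^\alpha)}{1-\alpha}.$$
The limiting case $\alpha=1$ is the von Neumann entropy.

### Results

**Theorem 1.** Assume (A1)–(A3). There is $c>0$ such that the following hold.

(a) *Dyson singularity.* As $\Gamma\to\infty$,
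$$\overline{\operatorname{tr}\Pi_\Gamma(x,x)}=\frac{\sigma^2}{\Gamma^{2}}\,\bigl(1+O(\Gamma^{-c})\bigr).$$

(b) *Fisher's law.* As $r\to\infty$,
$$\sum_{d>r}\overline{\|P(x,x+d)\|_2^2}=\frac1{24\,r}\,\bigl(1+O(r^{-c})\bigr).$$

(c) *Refael–Moore law.* For every $\alpha\in[\frac12,\infty)$, as $L\to\infty$,
$$\mathbb E\,S_\alpha(L)=\frac{\ln2}{3}\,\ln L+O(1).$$

For the dynamics, define
$$m_q(t)=\frac1t\int_0^t\sum_d|d|^q\;\overline{\|e^{-it'H}(x+d,x)\|_2^2}\;dt'.$$
Let $\tau$ be the positive random variable with $\mathbb Ee^{-\lambda\tau}=\sqrt{2\lambda}/\sinh\sqrt{2\lambda}$. It has an exponential tail, $\mathbb E\tau=\frac13$ and $\mathbb E\tau^2=\frac7{45}$. Put
$$\mu_1(t)=\frac13\ln\ln t,\qquad \mu_q(t)=\frac{\mathbb E\tau^q}{2q-2}\Bigl(\frac{\ln t}{\sigma}\Bigr)^{2q-2}\quad(q>1).$$
The upper bound on transport needs one more assumption.

- **(R)** The $T_x$ are independent and bounded, and satisfy [Sh, Assumptions 2.1–2.3]. That is, their supports have nonempty interior in $\mathrm{GL}_N(\mathbb C)$, each real coordinate has a uniformly Hölder conditional law given the others, and $\mathbb E\|T_x^{-1}\|^2<\infty$.

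**Theorem 2.** Assume (A1)–(A3). Then $\liminf_{t\to\infty}m_q(t)/\mu_q(t)\ge1$ for every $q\ge1$. If (R) also holds, then
$$m_q(t)\sim\mu_q(t)\quad(q\ge1),\qquad m_q(t)=O(1)\quad(0<q<1).$$

Both theorems follow from a description of the low-energy states, Theorem 7.

**Spin chains.** By the Jordan–Wigner transformation, the case $N=1$ is the random XX chain. There $S_\alpha(L)$ is the entropy of $L$ consecutive spins, and $\langle S^z_xS^z_y\rangle=-|P(x,y)|^2$ for $x\ne y$. For the critical random transverse-field Ising chain in its quasi-free ground state, the entropy of $L$ spins is $\frac12S_\alpha(2L)$, with mean $\frac{\ln2}6\ln L+O(1)$. Bernoulli couplings are allowed in both models.

**Chiral band matrices.** Suppose the $T_x$ are i.i.d. with a law invariant under adjoints, as for Ginibre blocks. Then $M_1$ and $M_1^{-1}$ have the same law, so $\xi_j=-\xi_{N+1-j}$ and every odd width is critical. (By (F1) below, the Ginibre exponents are distinct, contrary to the degeneracy asserted in [Sh, Theorem 8.1]. We do not use that statement.)

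### Previous work

*Entanglement and correlations.* Fisher [F] derived the random singlet picture and the decay $d^{-2}$ by a nonrigorous renormalization group. By the same method, Refael and Moore [RM] predicted (c). Hoyos, Vieira, Laflorencie and Miranda [HVLM] predicted the amplitude $1/(12d^2)$ at odd distances, whose sum is (b). To my knowledge neither prediction had been proved, even for $N=1$. The entanglement at this transition is raised as an open question in [DSS]. The closest theorem is a logarithmic lower bound for a different model, the weakly disordered random dimer chain [MPS].

*Transport.* Index theory shows that localization must fail at the transition [PS], and logarithmic transport was predicted in [BAK]. The best rigorous result is due to Marković and Schulz-Baldes [MS]. For $N=1$, on a chain of $n$ sites, and at times with $\ln t\asymp n^a$, $a>\frac12$, they prove a lower bound of order $(\ln t)^{(q-1)/a}$. They obtain it by showing that the lowest eigenfunction has two localization centres. Theorem 2 treats the infinite system, all large times and all widths. It reaches the exponent $2q-2$ and, under (R), gives the matching upper bound and the constant.

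*Density of states.* For $N=1$, the law (a) goes back to Dyson [Dy] and was proved in generality by Kotowski and Virág [KV]. De Moor, Sadel and Schulz-Baldes [DSS] obtained a better error term than ours, and allowed cells coupled by rank-one operators. For $N\ge2$ the singularity was predicted in [BMF], and (a) appears to be its first proof.

*Methods.* Describing small eigenvalues by Brownian extrema [NP] is an idea used for Sinai's walk by Bovier and Faggionato [BF]. See [CGH] for a rigorous infinite-disorder fixed point in a classical chain.

We prove (b) only in summed form, and we do not treat interacting chains.

### Conventions

Constants $c,C>0$ may depend on the law of the disorder and on fixed parameters. A quantity depending on a large scale $\ell$ is *negligible* if it is bounded by $C_m\ell^{-m}$ for every $m$, with deterministic $C_m$. We write $A\approx B$ if $\|A-B\|$ is negligible. For operators of rank $O(\ell)$ this implies the same in trace norm. An event is *overwhelming* if its complement has negligible probability.

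## 2. Zero-energy channels

For $N\ge2$, (A2) makes the semigroup generated by the support of $M_1$ Zariski dense in the real algebraic group $\mathrm{GL}_N(\mathbb K)$. We use three classical consequences of this and (A1); see [BQ, Chapters 10–14]. They are trivial for $N=1$.

For a complete flag $\Phi$ in $\mathbb K^N$, let $\omega_j(\Phi)$ be a unit $j$-vector representing its $j$-dimensional subspace. Let $\mathcal Pf(\Phi)=\mathbb Ef(M_1\Phi)$.

- **(F1)** (Guivarc'h–Raugi, Gol'dsheid–Margulis.) $\xi_1>\dots>\xi_N$.
- **(F2)** (Le Page.) There is a unique stationary law $\mathfrak m$ on flags. For all small $\gamma>0$, $\|\mathcal P^nf-\mathfrak m(f)\|_{C^\gamma}\le Ce^{-cn}\|f\|_{C^\gamma}$.
- **(F3)** (Guivarc'h.) For some $\gamma>0$, $\sup_{|\omega|=1}\int|\langle\omega,\omega_j(\Phi)\rangle|^{-\gamma}\,d\mathfrak m(\Phi)<\infty$.

Oseledets' theorem gives splittings into lines, $\mathbb K^N=\bigoplus_j\mathcal E_n^j$, with $M_n\mathcal E^j_{n-1}=\mathcal E^j_n$. The flag $\Phi_n$ formed by the spaces $\bigoplus_{i\le j}\mathcal E_n^i$ depends only on $(M_i)_{i\le n}$ and has law $\mathfrak m$. The complement $\bigoplus_{i>j}\mathcal E^i_n$ depends only on $(M_i)_{i>n}$.

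The projection onto the first space along the second has norm at most $|\langle\omega,\omega_j(\Phi_n)\rangle|^{-1}$, where $\omega$ represents the orthogonal complement of the second. Indeed, that norm is the reciprocal of the smallest cosine of the principal angles, and the inner product has modulus equal to the product of all these cosines. Let $O_n^j$ be the projection onto $\mathcal E_n^j$ along the other lines. By independence and (F3),
$$K_x=\max(\|T_x\|,\|T_x^{-1}\|)\,\max_j\|O^j_{\lfloor x/2\rfloor}\|\ \ge1$$
has a finite moment of some positive order.

Let the columns of $Z_0$ be unit vectors in $\mathcal E_0^1,\dots,\mathcal E_0^N$, and define $Z_x$ for all $x$ by $Z_x^*T_xZ_{x-1}=(-1)^x$. For any sequence $\psi$,
$$Z_w^*(H\psi)_w=(-1)^w\bigl(Z_{w-1}^{-1}\psi_{w-1}-Z_{w+1}^{-1}\psi_{w+1}\bigr).\tag{2.1}$$
In particular the $j$-th column $z^j_x$ of $Z_x$ solves $Hz^j=0$. So do its restrictions to the even sites and to the odd sites.

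Let $\zeta_x^j$ be the $j$-th row of $Z_x^{-1}$, and put $V^j_{2n}=V^j_{2n+1}=\ln|z^j_{2n}|$. Then
$$K_x^{-1}e^{(-1)^xV_x^j}\le|z_x^j|\le K_xe^{(-1)^xV_x^j},\qquad |\zeta_x^j|\le K_xe^{-(-1)^xV^j_x}.\tag{2.2}$$
For even $x$ this follows from $z_x^j\zeta_x^j=O^j_{x/2}$. For odd $x$ use $Z_x^*=-Z_{x-1}^{-1}T_x^{-1}$, $Z_x^{-1}=-(T_xZ_{x-1})^*$ and $\zeta^j_xz^j_x=1$.

Decompose $\psi_x=\sum_j\psi_x^j$ into *channels* $\psi^j_x=z_x^j\zeta_x^j\psi_x$. Let $x,y$ have the same parity, and let $K$ bound $K_w$ on the interval joining them. Summing (2.1) gives
$$\begin{aligned}|\psi_x^j-z_x^j\zeta_y^j\psi_y|&\le K^2\sum_w e^{(-1)^x(V_x^j-V_w^j)}|(H\psi)_w|,\\ |z_x^j\zeta_y^j\psi_y|&\le K^2e^{(-1)^x(V_x^j-V^j_y)}|\psi_y|,\end{aligned}\tag{2.3}$$
where $w$ runs strictly between $x$ and $y$.

**Lemma 3.** There is $\sigma>0$ with the following property. For each $\ell$, the disorder can be coupled to a two-sided Brownian motion $W$ with $\operatorname{Var}W(t)=\sigma^2|t|$ so that, with $\delta=\ell^{1/3}$ and with overwhelming probability, for all $|x|,|y|\le\ell$,
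$$K_x\le e^\delta,\qquad |V_x^k-W(t)|\le\delta\quad\text{if }|t-x|\le2,$$
$$\bigl|V_x^j-V_y^j-\tfrac12\xi_j(x-y)\bigr|\le\delta+\tfrac14|\xi_j||x-y|\quad\text{if }j\ne k.$$

*Proof.* With overwhelming probability, $\ln K_x\le\ell^{0.3}$ for $|x|\le2\ell$. Put
$$y_j(M,\Phi)=\ln|{\wedge^j}M\,\omega_j(\Phi)|-\ln|{\wedge^{j-1}}M\,\omega_{j-1}(\Phi)|.$$
Let $a_n$ be the distance from $z_{2n}^j$ to $\bigoplus_{i<j}\mathcal E_n^i$. Then $\ln(a_n/a_{n-1})=y_j(M_n,\Phi_{n-1})$ and $1\le|z^j_{2n}|/a_n\le K_{2n}$. By the ergodic theorem, $\bar y_j=\mathbb Ey_j(M_1,\cdot)$ therefore has $\mathfrak m$-mean $\xi_j$.

The function $y_j(M,\cdot)$ is bounded by $C\ln\max(\|M\|,\|M^{-1}\|)$. Both it and the map $\Phi\mapsto M\Phi$ have Lipschitz constants polynomial in $\|M^{\pm1}\|$. By (A1), $\bar y_j$ is Hölder with a small exponent. By (F2), so is $\chi_j=\sum_{n\ge0}\mathcal P^n(\bar y_j-\xi_j)$. Set
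$$d_j(M,\Phi)=y_j(M,\Phi)-\xi_j+\chi_j(M\Phi)-\chi_j(\Phi).$$
Then $d_j(M_1,\Phi)$ has mean zero and moments of all orders, uniformly in $\Phi$. Moreover,
$$V^j_{2n}-V^j_{2m}=\xi_j(n-m)+\sum_{m<i\le n}d_j(M_i,\Phi_{i-1})+O(1+\ln K_{2m}+\ln K_{2n}).\tag{2.4}$$
By Burkholder's inequality, with overwhelming probability all these martingale sums with $|m|,|n|\le\ell$ are at most $\ell^{0.1}\sqrt{n-m}$ in modulus. Since $\xi_j\neq0$ for $j\ne k$, this proves the last assertion.

The function $w(\Phi)=\mathbb Ed_k(M_1,\Phi)^2$ is also Hölder. Define $2\sigma^2=\mathfrak m(w)$. If $\sigma=0$, the continuous function $d_k$ vanishes on the product of the supports of $M_1$ and $\mathfrak m$. This contradicts (A2), because $d_k(\lambda M,\Phi)=d_k(M,\Phi)+\ln|\lambda|$.

Now start at $n=-n_0=-\lceil\ell\rceil$. Given the past, embed the centred law of $d_k(M_n,\Phi_{n-1})$ in a standard Brownian motion $B$ by Skorokhod embedding. Then draw $(T_{2n-1},T_{2n})$ from its conditional law given that increment. This reproduces the law of the disorder.

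The increments of the embedding times $t_n$ have conditional mean $w(\Phi_{n-1})$ and bounded moments of all orders. By (F2), $\sum_i(w(\Phi_{i-1})-2\sigma^2)$ is a martingale plus a bounded term. Burkholder's inequality gives $|t_n-2\sigma^2(n+n_0)|\le\ell^{0.6}$ for $|n|\le n_0$, with overwhelming probability.

Take $W(t)=B(\sigma^2(t+2n_0))-B(2\sigma^2n_0)$, extended independently to $t<-2n_0$. With overwhelming probability, the relevant Brownian increments over times $O(\ell^{0.6})$ are at most $\ell^{0.31}$. Together with (2.4), this finishes the proof. ∎

## 3. Bars of Brownian motion

Almost surely, distinct local extrema of $W$ have distinct values. For a local maximum $a$, let $[a_-,a_+]$ be the component of $\{W\le W(a)\}$ containing $a$. Take the minimizers of $W$ on $[a_-,a]$ and on $[a,a_+]$, and let $b$ be the one with the higher value. We call $(a,b)$ a *bar*, of height $h=W(a)-W(b)$ and length $l=|a-b|$. This is the pairing of persistent homology.

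The same rule applied to $-W$ takes $b$ back to $a$. Indeed, on the component of $\{W\ge W(b)\}$ containing $b$, the maximum on the side of $a$ is $W(a)$, and the maximum on the other side is larger. Thus every local extremum is an endpoint of exactly one bar. We use two facts.

- **(B1)** The bar of a maximum $a$ has height at least $h$ if and only if, on both sides of $a$, $W$ reaches $W(a)-h$ before exceeding $W(a)$. The symmetric statement holds for minima.
- **(B2)** An interval on which $W$ oscillates by less than $h$ contains at most one endpoint of a bar of height at least $h$.

(B1) restates the definition. It excludes two maxima, or two minima, in (B2). Suppose the interval contained such a maximum $a$ and such a minimum $b$. To their right, $W$ would have to reach $W(a)-h<W(b)$ before exceeding $W(a)$. It would also have to reach $W(b)+h>W(a)$ before going below $W(b)$. This is impossible.

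Apply (B2) between successive displacements of $W$ by $h/3$. It follows that the number of endpoints in $[-\ell,\ell]$ of bars of height at least $h$ has finite second moment, which is $O(\ell^2)$ for $h\ge1$. By stationarity of increments, bars have an intensity $\nu(dh,dl)$ per unit length.

The following formula is known from [F, NP]. We include a short proof.

**Lemma 4.** $\nu(dh,dl)=\sigma^2h^{-3}\,dh\;\mathbb P(h^2\tau/\sigma^2\in dl)$.

*Proof.* By scaling, take $\sigma=1$. For $\gamma>0$, let $A(\gamma)$ be the maximum of $W$ between $0$ and the first positive time at which $W=-\gamma$, and let $t_+(\gamma)$ be its location. For $\alpha>0$, let $-D(\alpha)$ be the minimum of $W$ between the last negative time at which $W=\alpha$ and $0$. Bars with $b<0<a$ correspond bijectively to solutions of
$$A(\gamma)=\alpha,\qquad D(\alpha)=\gamma,$$
through $\alpha=W(a)$ and $\gamma=-W(b)$.

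Put $\kappa=\sqrt{2\lambda}$. The two-sided exit formula and the strong Markov property at the hitting time of $\alpha$ give
$$\mathbb E[e^{-\lambda t_+(\gamma)};A(\gamma)\in d\alpha]=\mathsf k(\alpha,\gamma)\,d\alpha,\qquad \mathsf k(\alpha,\gamma)=\frac{\sinh\kappa\gamma}{(\alpha+\gamma)\sinh\kappa(\alpha+\gamma)}.$$
The corresponding density for the left half of the path is $\mathsf k(\gamma,\alpha)\,d\gamma$.

Condition on the left half. The function $D$ takes countably many values, since they are depths of local minima. Sum the last formula over these values $\gamma$, restricting $\alpha$ to $\{D(\alpha)=\gamma\}$, and then average over the left half. This shows that bars with $b<0<a$, weighted by $e^{-\lambda l}$, have intensity $\mathsf k(\alpha,\gamma)\mathsf k(\gamma,\alpha)\,d\alpha\,d\gamma$.

Bars covering $0$ have intensity $l\,\nu(dh,dl)$, and there are two orientations. So the $h$-density of $\int le^{-\lambda l}\nu(dh,dl)$ is
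$$2\int_0^h\frac{\sinh\kappa\alpha\,\sinh\kappa(h-\alpha)}{h^2\sinh^2\kappa h}\,d\alpha=\frac{\kappa h\cosh\kappa h-\sinh\kappa h}{\kappa h^2\sinh^2\kappa h}=-\frac1{h^3}\,\partial_\lambda\frac{\kappa h}{\sinh\kappa h}.$$
Uniqueness of Laplace transforms proves the lemma. ∎

In particular,
$$\nu(h>\Gamma)=\frac{\sigma^2}{2\Gamma^2},\qquad \int_l l\,\nu(dh,dl)=\frac{dh}{3h},\qquad \nu(l>r)=\frac1{6r},\qquad \nu(h\le\Gamma,\ l>r)\le\frac Cr\,e^{-cr/\Gamma^2}.\tag{3.1}$$

## 4. Barriers and locality

Call a finite interval $I$ of sites an *$h$-barrier* if it contains neighbours $w,w+1$ with the following property. Whenever $E\in\mathbb C$, $|E|\le e^{-h}$, and $H\psi=E\psi$ at the interior sites of $I$,
$$(1+\|T_{w+1}\|)(|\psi_w|+|\psi_{w+1}|)\le e^{-3h}\max_I|\psi|.\tag{4.1}$$
This property depends only on the hoppings inside $I$.

**Lemma 5.** There is $h_*\ge1$ such that, for $h\ge h_*$, an interval of length $r$ contains more than $cr/h^2$ disjoint $h$-barriers, except with probability $Ce^{-cr/h^2}$.

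*Proof.* Let $m=2\lceil h^2\rceil$. By independence of disjoint even translates, it suffices to show that $[-9m,9m]$ is an $h$-barrier with probability bounded below.

Apply Lemma 3 with $\ell=10m$, so that $\delta=O(h^{2/3})$. By Brownian scaling, the event that $|W(t)-th/m|\le h/10$ for all $|t|\le\ell$ has probability bounded below. Work on its intersection with the event of Lemma 3. There every channel, including the $k$-th, has a drift.

For $|x|\le8m$ and each $j$, choose $y=x\pm m$ so that $(-1)^x(y-x)$ has the sign of that drift. Then
$$(-1)^x(V^j_x-V^j_y)\le-\tfrac45h+2\delta,\qquad (-1)^x(V_x^j-V_w^j)\le\tfrac15h+2\delta$$
for $w$ between $x$ and $y$. By (2.3), for large $h$,
$$|\psi_x|\le N(1+m)e^{4\delta-4h/5}\max_{|y-x|\le m}|\psi_y|\le e^{-h/2}\max_{|y-x|\le m}|\psi_y|.$$
Iterate eight times from $x=0$ and from $x=1$. Since $\|T_1\|\le e^\delta$, this gives (4.1) with $w=0$. ∎

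We smooth the sign function at energy $e^{-\Gamma}$ by $f_\Gamma(E)=\frac2\pi\arctan(e^\Gamma E)$. It satisfies
$$|f_\Gamma(E)|\le e^\Gamma|E|,\qquad|\operatorname{sgn}E-f_\Gamma(E)|\le e^{-\Gamma}/|E|.\tag{4.2}$$

**Lemma 6.** For $\Gamma\ge1$ and $r\ge0$,
$$\mathbb E\,\|1_{\{y:|y-x|>r\}}f_\Gamma(H)1_{\{x\}}\|\le C\Gamma e^{-cr/\Gamma^2}.$$

*Proof.* We may take $r\ge2$ to be an integer. We treat $y>x$; the other side is the same. Write
$$f_\Gamma(H)=\frac1\pi\int_{e^{-\Gamma}}^\infty\bigl[(H-i\eta)^{-1}+(H+i\eta)^{-1}\bigr]\,d\eta.$$
Let $\psi$ be a column of $(H\mp i\eta)^{-1}1_{\{x\}}$, and let $U(y)=\sum_{y'>y}|\psi_{y'}|^2\le\eta^{-2}$. For $y\ge x$, the imaginary part of $\langle1_{>y}\psi,(H\mp i\eta)1_{>y}\psi\rangle$ gives
$$\eta\,U(y)\le\|T_{y+1}\|\,|\psi_y|\,|\psi_{y+1}|.\tag{4.3}$$

Suppose $\eta=e^{-h}$ with $h_*\le h\le\Gamma$. For an $h$-barrier $[a,b]$ to the right of $x$, (4.1) and (4.3) give $U(b)\le\eta^5U(a-1)\le\frac12U(a-1)$. By Lemma 5, $\mathbb E\sqrt{U(x+r)}\le C\eta^{-1}e^{-cr/\Gamma^2}$.

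Suppose $\eta\ge e^{-h_*}$. From (4.3), $U(y+1)\le U(y-1)\|T_{y+1}\|/(\eta+\|T_{y+1}\|)$. Using every second bond, we get $\mathbb E\sqrt{U(x+r)}\le\eta^{-1}\theta(\eta)^{\lfloor r/2\rfloor}$, where
$$\theta(\eta)=\max_{y=0,1}\mathbb E\sqrt{\|T_y\|/(\eta+\|T_y\|)}.$$
This function is decreasing, less than $1$, and $O(\eta^{-c})$ by (A1). Integrating the two bounds over $\eta$ proves the lemma. ∎

## 5. The random singlet theorem

Fix a large $\ell$ and the coupling of Lemma 3. Set
$$\delta=\ell^{1/3},\qquad\Delta=\ell^{3/8},\qquad h_0=\ell^{0.496},\qquad h_1=\ell^{0.499},\qquad\rho=\ell^{0.99}.$$
The intervals $[i\rho,(i+1)\rho)$ are called *cells*. Let $J_0\subset J_1\subset J$ be the unions of the cells meeting $[-\frac\ell{10},\frac\ell{10}]$, $[-\frac\ell4,\frac\ell4]$ and $[-\frac\ell2,\frac\ell2]$. Let $\mathcal B$ be the set of bars $\beta$ with an endpoint in $J_0$ and height $h_\beta\in[2h_0,h_1/2]$.

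A *band function* is a Borel function $F$ with $|F|\le1$ that is uniformly negligible on $|E|>e^{-3h_0}$ and on $|E|\le e^{-h_1/3}$. We also fix up to three deterministic *marked heights*. All estimates are uniform in their choice.

**Theorem 7.** There is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le C\ell^{-0.08}$ on which the following holds. No $h_\beta$, $\beta\in\mathcal B$, is within $2\Delta$ of a marked height, and the endpoints of these bars lie in distinct cells. Each $\beta\in\mathcal B$ carries a unit vector $u_\beta$ on the even sites of the cell of its maximum, and a unit vector $v_\beta$ on the odd sites of the cell of its minimum. With $R_\beta=u_\beta u_\beta^*+v_\beta v_\beta^*$:

1. *(Energy.)* $(\Pi_{h_\beta-\Delta}-\Pi_{h_\beta+\Delta})R_\beta\approx R_\beta$.
2. *(Singlet.)* $Qu_\beta\approx v_\beta$ and $Qv_\beta\approx u_\beta$.
3. *(Decoupling.)* $1_JF(H)R_\beta\approx R_\beta F(H)R_\beta$, uniformly over Borel $F$ with $|F|\le1$.
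4. *(Completeness.)* $F(H)1_{J_0}\approx\sum_{\beta\in\mathcal B}F(H)R_\beta1_{J_0}$ for every band function $F$.

Moreover, for every band function $F$,
$$\mathbb E\bigl[\,\|F(H)1_{J_0}\|_1+|\mathcal B|\,;\ \mathcal G^c\bigr]\le C\ell^{-0.07}.\tag{5.1}$$

Thus, up to a negligible error, the ground state fills $(u_\beta-v_\beta)/\sqrt2$ and leaves $(u_\beta+v_\beta)/\sqrt2$ empty.

*Proof.* Let $\Omega$ be the event on which the bounds of Lemma 3 hold and:

- **(Ω1)** $W$ oscillates by at most $h_0/4$ on each cell in $[-\ell,\ell]$;
- **(Ω2)** $W$ oscillates by more than $2h_1$ on each interval of length $\ell/10$ in $[-\ell,\ell]$;
- **(Ω3)** $1_{J^c}f_{h_1}(H)1_{J_1}\approx0$.

This event is overwhelming. For (Ω1) and (Ω2), use $h_0^2/\rho=\ell/h_1^2=\ell^{0.002}$ and the Brownian tail and small-ball bounds. For (Ω3), use Lemma 6 and Markov's inequality.

For a cell $I\subset J$, let $\varphi_I^+$ and $\varphi_I^-$ be the normalized restrictions of $z^k$ to the even and odd sites of $I$. These $O(\ell^{0.01})$ *cell vectors* are orthonormal. The extrema of $W$ on $I$ are a.s. attained in its interior. Let $h(\varphi_I^+)$ be the height of the bar of the maximum, and $h(\varphi_I^-)$ that of the minimum.

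**Step 1: low-energy states are locally combinations of cell vectors.** Work on $\Omega$. Let $\psi\in\operatorname{Ran}\Pi_{h_0}$ be a unit vector, so $\|H\psi\|\le e^{-h_0}$. For $x\in J$ and $j\ne k$, apply (2.3) with $y=x\pm2\lfloor\ell/10\rfloor$, choosing the sign as in Lemma 5. This gives
$$|\psi_x^j|\le e^{3\delta}(e^{-c\ell}+\ell e^{-h_0}),$$
which is negligible. For $j=k$ and $x,y$ of equal parity in one cell, (2.3) and (Ω1) give
$$|\psi_x^k-z_x^k\zeta_y^k\psi_y|\le\ell e^{4\delta-3h_0/4}.$$
So on each parity class of each cell, $\psi$ is negligibly close to a multiple of the cell vector. Hence
$$1_J\Pi_{h_0}\approx\sum_\varphi\varphi\varphi^*\,\Pi_{h_0}.\tag{5.2}$$
A band function satisfies $F(H)\approx F(H)\Pi_{h_0}$. Taking adjoints in (5.2) therefore gives
$$F(H)1_{J_0}\approx\sum_{\operatorname{supp}\varphi\subset J_0}F(H)\varphi\varphi^*.\tag{5.3}$$

**Step 2: the good event.** Let $\mathcal G$ be the part of $\Omega$ on which no $h_\beta$ is within $2\Delta$ of a marked height and the following holds. For distinct cells $I_1,\dots,I_4\subset[-\ell,\ell]$, with $m_i$ either the maximum or the minimum of $W$ on $I_i$,
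$$|m_1-m_2|\ge2\Delta,\qquad|m_1-m_2-m_3+m_4|\ge2\Delta.\tag{5.4}$$

Condition on the increments of $W$ to the left of the rightmost cell involved. Each combination in (5.4) then has density at most $C\rho^{-1/2}$. So (5.4) fails with probability at most $C\ell^{0.04}\Delta\rho^{-1/2}=C\ell^{-0.08}$. By Lemma 4, the condition on marked heights fails with probability at most $C\ell\Delta h_0^{-3}=C\ell^{-0.113}$.

On $\Omega$, both $\|F(H)1_{J_0}\|_1$ and $|\mathcal B|$ are $O(\ell^{0.01})$, by (5.3) and (B2). Their second moments are $O(\ell^2)$, so $\Omega^c$ contributes negligibly. This proves (5.1).

**Step 3: the energy of a cell vector.** We claim that on $\mathcal G$, for $h\in[h_0,h_1]$,
$$h(\varphi)\le h-\Delta\ \Rightarrow\ \Pi_h\varphi\approx0,\qquad\quad h(\varphi)\ge h+\Delta\ \Rightarrow\ \Pi_h\varphi\approx\varphi.\tag{5.5}$$
We treat $\varphi=\varphi_I^+$. For $\varphi_I^-$, exchange the parities and replace $W$ by $-W$. Let $a$ be the maximizer of $W$ on $I$.

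Suppose $h(\varphi)\le h-\Delta$. On one side of $a$, the path exceeds $W(a)$ before going below $W(a)-h+\Delta$. By (Ω2) it first does so within distance $\ell/10$, in some cell $I'\ne I$. By (5.4), $\max_{I'}W\ge W(a)+2\Delta$. By (Ω1), $W\ge W(a)-h+\Delta$ on the convex hull of $I\cup I'$.

Let $y\in I'$ be an even site within distance $2$ of the maximizer on $I'$. For a unit vector $\psi\in\operatorname{Ran}\Pi_h$ and even $x\in I$, (2.3) gives
$$|\psi_x^k|\le e^{4\delta}\bigl(e^{-2\Delta}+\ell e^{h-\Delta}e^{-h}\bigr).$$
This is negligible, as are the other channels by Step 1. Hence $\langle\varphi,\psi\rangle\approx0$, which is the first implication.

Suppose $h(\varphi)\ge h+\Delta$. Let $s_-<a<s_+$ be the nearest points at which $W=W(a)-h-\Delta$. By (B1), $W\le W(a)$ on $[s_-,s_+]$. By (Ω1) and (Ω2), this interval contains $I$ and has length less than $\ell/10$. Any other cell meeting it either lies inside it or contains one of $s_\pm$. In both cases the maximum on that cell is at most $W(a)$, and hence at most $W(a)-2\Delta$ by (5.4).

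Let $\tilde z$ be the restriction of $z^k$ to the even sites of $[s_-,s_+]$. Then $H\tilde z$ is supported on two sites, next to $s_\pm$. By (2.2),
$$\|1_I\tilde z\|\ge e^{W(a)-2\delta},\qquad\|\tilde z-1_I\tilde z\|\le\ell e^{W(a)+2\delta-2\Delta},\qquad\|H\tilde z\|\le2e^{W(a)+3\delta-h-\Delta}.$$
Since $\|(1-\Pi_h)\tilde z\|\le e^h\|H\tilde z\|$, the second implication follows.

**Step 4: pairing.** Consider bars with height in $[h_0,h_1]$ and an endpoint in $J$. By (Ω2) they have length less than $\ell/10$. By (Ω1), (B1) and (B2), their endpoints lie in distinct cells and are extrema of those cells. For $\beta\in\mathcal B$, let $u_\beta,v_\beta$ be the corresponding cell vectors. They are supported in $J_1$.

Assertion 1 follows from (5.5). So does assertion 4: in (5.3), terms with $h(\varphi)<2h_0$ or $h(\varphi)>h_1/2$ are negligible, by (5.5) with $h=3h_0$ or $h=h_1/3$.

Fix $\beta\in\mathcal B$ and put $\Sigma=\Pi_{h_\beta-\Delta}-\Pi_{h_\beta+\Delta}$. By the second inequality in (5.4), every cell vector $\varphi\ne u_\beta,v_\beta$ has $|h(\varphi)-h_\beta|\ge2\Delta$. So $\Sigma\varphi\approx0$ by (5.5). Now (5.2) gives $1_J\Sigma\approx R_\beta$, and
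$$1_JF(H)R_\beta\approx1_J\Sigma F(H)R_\beta\approx R_\beta F(H)R_\beta.$$
This is assertion 3.

Finally, assertion 1 with (4.2), then (Ω3), then assertion 3 give
$$Qu_\beta\approx f_{h_1}(H)u_\beta\approx1_Jf_{h_1}(H)u_\beta\approx R_\beta f_{h_1}(H)u_\beta.$$
Odd functions of $H$ exchange the two sublattices, so the last vector is a multiple of $v_\beta$. Its norm is $\approx1$ because $Q$ is unitary. Absorb the phase into $v_\beta$ and use $Q^2=1$ to obtain assertion 2. ∎

## 6. Proof of Theorem 1

Two kinds of error recur. By (5.1), working on $\mathcal G$ costs $O(\ell^{-0.07})$ in expectation. By (3.1), the expected number of bars of height at least $h_0$ with an endpoint within $2\rho$ of a given point is $O(\rho/h_0^2)=O(\ell^{-0.002})$. Each bar contributes at most $2$ to the sums below. So at that cost we may ignore cells that straddle the ends of a given interval.

Let $\Gamma_1<\Gamma_2$ be marked heights in $[\ell^{0.497},2\ell^{0.498}]$. By (4.2), $f_{\Gamma_2}-f_{\Gamma_1}$ is a band function. On the energy window of $\beta$ it is $\approx\operatorname{sgn}$ if $\Gamma_1<h_\beta<\Gamma_2$, and $\approx0$ otherwise. So on $\mathcal G$,
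$$(f_{\Gamma_2}-f_{\Gamma_1})(H)\,1_{J_0}\approx\sum_{\beta\in\mathcal B:\ \Gamma_1<h_\beta<\Gamma_2}(v_\beta u_\beta^*+u_\beta v_\beta^*)\,1_{J_0}.\tag{6.1}$$

### Part (a)

Write $n(\Gamma)=\overline{\operatorname{tr}\Pi_\Gamma(x,x)}$. Define $\ell$ by $\Gamma=\ell^{0.498}$, mark $\Gamma$ and $2\Gamma$, and let $\Lambda=[1,2\lceil\Gamma^2\rceil]\subset J_0$. On $\mathcal G$, assertions 1 and 4 give
$$(\Pi_\Gamma-\Pi_{2\Gamma})1_\Lambda\approx\sum_{\Gamma<h_\beta<2\Gamma}R_\beta1_\Lambda.$$
Take the expected trace and divide by $|\Lambda|$:
$$n(\Gamma)-n(2\Gamma)=2\nu(\Gamma<h<2\Gamma)+O(\Gamma^{-2}\ell^{-0.002}).$$
Sum this over $\Gamma,2\Gamma,4\Gamma,\dots$. Since $\ker H=0$, we have $n(\infty)=0$, and (3.1) proves (a).

### Part (b)

For bounded $F$, put
$$\mathcal T_r(F)=\sum_{|d|>r}\overline{\|F(H)(x+d,x)\|_2^2}.$$
Its square root is a seminorm, and $\mathcal T_r(F)\le\overline{\operatorname{tr}|F|^2(H)(x,x)}$. Given a large $r$, choose
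$$r=\ell^{0.995},\qquad\Gamma_1=\ell^{0.497},\qquad\Gamma_2=\ell^{0.498},\qquad\Lambda=[1,2\lceil r\rceil],\tag{6.2}$$
and mark $\Gamma_1,\Gamma_2$. Then $r/\Gamma_1^2=\Gamma_2^2/r=\ell^{0.001}$. By stationarity,
$$|\Lambda|\,\mathcal T_r(F)=\mathbb E\sum_{x\in\Lambda}\ \sum_{|y-x|>r}\|F(H)(y,x)\|_2^2.\tag{6.3}$$

By Lemma 6, $\mathcal T_r(f_{\Gamma_1})$ is negligible. By (4.2) and part (a),
$$\mathcal T_r(\operatorname{sgn}-f_{\Gamma_2})\le n(\Gamma_2/2)+Ne^{-\Gamma_2}=O(r^{-1-c}).$$

For $F=f_{\Gamma_2}-f_{\Gamma_1}$, insert (6.1) into (6.3). The rank-one terms have disjoint supports. An endpoint whose cell lies in $\Lambda$ contributes $1$ if its bar has length $l>r+2\rho$, and $0$ if $l<r-2\rho$. By (3.1), the expected number of such endpoints with intermediate length is $O(\rho/r)$. Hence
$$\mathcal T_r(F)=2\nu(\Gamma_1<h<\Gamma_2,\ l>r)+O(r^{-1-c})=\frac1{3r}+O(r^{-1-c}),$$
where the second equality again uses (3.1). The triangle inequality gives, with a smaller $c$,
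$$\mathcal T_r(\operatorname{sgn})=\frac1{3r}+O(r^{-1-c}).\tag{6.4}$$
Positive and negative $d$ contribute equally, and $P=-Q/2$ off the diagonal. This proves (b).

### Part (c)

Let $\Lambda=[1,L]$ and $Y=1_{\Lambda^c}Q1_\Lambda$. With $P_\Lambda=1_\Lambda P1_\Lambda$, we have $4P_\Lambda(1-P_\Lambda)=Y^*Y$. So each eigenvalue $\lambda$ of $P_\Lambda$ corresponds to a singular value $s=2\sqrt{\lambda(1-\lambda)}\in[0,1]$ of $Y$.

For $\alpha\ge\frac12$, we have $g_\alpha(\lambda)=O(s)$ near $s=0$ and $g_\alpha(\lambda)=\ln2+O(1-s)$ near $s=1$. Thus $|g_\alpha(\lambda)-s^2\ln2|\le Cs(1-s)$, and
$$\bigl|S_\alpha(L)-\ln2\,\|Y\|_2^2\bigr|\le C\bigl(\|Y\|_1-\|Y\|_2^2\bigr).$$
It therefore suffices to prove
$$\mathbb E\|Y\|_2^2=\tfrac13\ln L+O(1),\qquad\mathbb E\|Y\|_1\le\tfrac13\ln L+O(1).\tag{6.5}$$

For the first claim, note that the pairs of sites at distance $d$ with exactly one site in $\Lambda$ form two runs of $\min(d,L)$ consecutive pairs. Parity effects cost $O(1)$ in total, since $\sum_y\|Q(y,x)\|_2^2=N$. Thus
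$$\mathbb E\|Y\|_2^2=\sum_{r=0}^{L-1}\mathcal T_r(\operatorname{sgn})+O(1),$$
and (6.4) applies.

For the second claim, fix a large constant $\Gamma_*$ and write
$$Q=f_{\Gamma_*}(H)+\sum_{\Gamma=2^i\Gamma_*,\ i\ge0}F_\Gamma(H),\qquad F_\Gamma=f_{2\Gamma}-f_\Gamma.$$
The series converges strongly, and hence in trace norm after multiplication by $1_\Lambda$. By Lemma 6, the first term contributes $O(1)$ to $\mathbb E\|Y\|_1$.

For a given $\Gamma$, define $\ell$ by $\Gamma=\ell^{0.498}$ and mark $\Gamma,2\Gamma$. Split $\Lambda$ into three possibly empty intervals: the sites $\Lambda_1$ within $\ell/20$ of its left end, the remaining sites $\Lambda_3$ within $\ell/20$ of its right end, and the rest $\Lambda_2$.

Summing Lemma 6 over $x\in\Lambda_2$ shows that $\mathbb E\|1_{\Lambda^c}F_\Gamma(H)1_{\Lambda_2}\|_1$ is negligible, uniformly in $L$. By (6.1), $\mathbb E\|1_{\Lambda^c}F_\Gamma(H)1_{\Lambda_1}\|_1$ is at most $O(\ell^{-0.002})$ plus the expected number of bars with height in $(\Gamma,2\Gamma)$, one endpoint in $\Lambda_1$ and the other outside $\Lambda$. After an even translation, the same holds for $\Lambda_3$.

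A bar of length $l$ has exactly one endpoint in an interval of length $L$ for a set of positions of measure $2\min(l,L)$. Hence, uniformly in $L$,
$$\mathbb E\|1_{\Lambda^c}F_\Gamma(H)1_\Lambda\|_1\le\int_{\Gamma<h<2\Gamma}2\min(l,L)\,d\nu+C\Gamma^{-c}.$$
The errors are summable over dyadic $\Gamma$. By (3.1),
$$\int_{h>1}2\min(l,L)\,d\nu\le2\int_1^{\sqrt L}\frac{dh}{3h}+2L\,\nu(h>\sqrt L)=\tfrac13\ln L+\sigma^2.$$
This proves (6.5), and with it Theorem 1. ∎

## 7. Proof of Theorem 2

Put $p_t(r)=\frac1t\int_0^t\mathcal T_r(e^{-it'\,\cdot})\,dt'$, so that $m_q(t)=\int_0^\infty qr^{q-1}p_t(r)\,dr$. We compare $p_t(r)$ with
$$\nu_t(r)=\nu(h<\ln t,\ l>r).$$
Lemma 4 gives, for $q\ge1$,
$$\int_1^\infty qr^{q-1}\nu_t(r)\,dr=\mu_q(t)+O(1).\tag{7.1}$$

### The lower bound

Use the parameters (6.2), with $\ln t$ as a third marked height. On $\mathcal G$, assertion 1 of Theorem 7 shows that the spectral measure of $u_\beta$ is concentrated on $t|E|\ge e^\Delta$ if $h_\beta<\ln t$, and on $t|E|\le e^{-\Delta}$ otherwise. Therefore
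$$\frac1t\int_0^t\|\sin(t'H)u_\beta\|^2\,dt'\approx\tfrac12\,1_{\{h_\beta<\ln t\}},\tag{7.2}$$
and likewise for $v_\beta$.

Suppose $\beta$ has length greater than $r+2\rho$ and the cell $I$ of $u_\beta$ lies in $\Lambda$. The part of $e^{-it'H}u_\beta$ on the odd sites is $-i\sin(t'H)u_\beta$. By assertion 3, its restriction to $J$ is negligibly close to a multiple of $v_\beta$. So it has negligible mass within distance $r$ of $I$.

The columns $x\in I$ therefore contribute at least $\|\sin(t'H)u_\beta\|^2$ to the sum in (6.3), up to a negligible error. The same holds for $v_\beta$, and distinct endpoints have distinct cells. Counting as in part (b), we obtain, uniformly in $t$,
$$p_t(r)\ge\nu_t(r)-Cr^{-1-c}\qquad(r\ge1).\tag{7.3}$$

Integrate against $qr^{q-1}\,dr$ from $1$ to $r_t=(\ln t)^{2+\varepsilon}$. For small $\varepsilon=\varepsilon(q)>0$, the error term contributes $o(\mu_q(t))$. By (3.1), the part of (7.1) beyond $r_t$ tends to zero. This proves the lower bound.

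### Localization down to the critical scale

From now on assume (R). Let $H_\Lambda$ be the restriction of $H$ to a finite interval $\Lambda$, and let $G_\Lambda(z)=(H_\Lambda-z)^{-1}$. We use two results of Shapiro.

- **(S1)** [Sh, Proposition 5.1, its proof, and Remark 5.4.] For some $s\in(0,1)$, uniformly in $\Lambda$, $x$ and $z\notin\mathbb R$,
$$\mathbb E\bigl[\|G_\Lambda(x,x-1;z)\|^s+\|G_\Lambda(x-1,x;z)\|^s\ \big|\ (T_y)_{y\ne x}\bigr]\le C.$$
- **(S2)** [Sh, Theorem 6.1.] For each compact subset of $\mathbb R\setminus\{0\}$ there is $s'>0$ such that $\mathbb E\|G_{[x,y]}(x,y;E)\|^{s'}\le Ce^{-c(y-x)}$ for all $E$ in that set and all large $y-x$.

These give no control of the localization length as $E\to0$. The next result bounds it by $|\ln|E||^{2+o(1)}$.

**Proposition 8.** Let $\kappa\in(0,\frac14)$. Then $\mathbb E\sup_F\|F(H)(x,y)\|$ decays faster than any power of $|x-y|$. Here the supremum is over Borel functions $|F|\le1$ that vanish on $|E|\le\exp(-|x-y|^{1/2-\kappa})$.

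*Proof.* Fix a deterministic $E_{\max}>2\sup_x\|T_x\|$.

**Step 1: a Wegner estimate.** The diagonal block of $(H_\Lambda-z)G_\Lambda=1$ and (S1) give $\mathbb E\|G_\Lambda(x,x;z)\|^s\le C|z|^{-s}$. An eigenvalue within $\eta$ of $E$ forces $\operatorname{Im}\operatorname{tr}G_\Lambda(E+i\eta)\ge1/(2\eta)$. By Markov's inequality, for real $E\ne0$,
$$\mathbb P\bigl(\|G_\Lambda(E)\|\ge\lambda/|E|\bigr)\le C|\Lambda|\lambda^{-s},\qquad\text{so}\qquad\mathbb E\|G_\Lambda(E)\|^{s/2}\le C|\Lambda||E|^{-s/2}.\tag{7.4}$$
In particular $E$ is a.s. not an eigenvalue, and (S1) extends to real $E\ne0$ by Fatou's lemma.

**Step 2: fixed energy.** Put
$$\mathcal K_n=\{E\in\mathbb R:\exp(-n^{(1-\kappa)/2})\le|E|\le E_{\max}\},\qquad b_x(E)=\sum_\pm\|G_{[x-n,x+n]}(x,x\pm n;E)\|_2^2.$$
We claim that for some $\gamma>0$ and all large $n$,
$$\sup_{E\in\mathcal K_n}\mathbb P\bigl(b_x(E)\ge e^{-n^\gamma}\bigr)\le e^{-n^\gamma}.\tag{7.5}$$

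Let $h=\ln(1/|E|)$. If an $h$-barrier lies strictly between $y,y'\in\Lambda$, then
$$\|G_\Lambda(y,y';E)\|\le|E|^3\|G_\Lambda(E)\|^2.\tag{7.6}$$
To see this, apply $G_\Lambda(E)$ to a unit vector at $y'$. Cut the result at the bond in (4.1), and keep the part containing $y$. By (4.1), $H_\Lambda-E$ maps this part to a vector of norm at most $|E|^3\|G_\Lambda(E)\|$. Applying $G_\Lambda(E)$ again gives (7.6).

*Case $h\ge n^{1/5}$.* By Lemma 5, there are barriers on both sides of $x$, except with probability $Ce^{-cn^\kappa}$. By (7.4), $\|G_{[x-n,x+n]}(E)\|\le|E|^{-5/4}$, except with probability $Cne^{-sh/4}$. Then (7.6) gives $b_x(E)\le Ce^{-h}$, which proves (7.5).

*Case $h<n^{1/5}$.* For $I=[y,y']$, put $a(I)=\mathbb E\|G_I(y,y';E)\|^{s/4}$. We use the decoupling argument of [Sh, Lemma 6.6]. If $I$ is split into $I'=[y,w]$ and $I''=[w+1,y']$, the resolvent identity gives
$$G_I(y,y')=-G_{I'}(y,w)\bigl(1-T_{w+1}^*G_I(w+1,w)\bigr)T_{w+1}^*\,G_{I''}(w+1,y').$$
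Integrating first over $T_{w+1}$ and using (S1), we get $a(I)\le C_0\,a(I')\,a(I'')$, with $C_0\ge1$ independent of $E$.

If $h^4\le|I|\le3h^4$, then (7.4), (7.6), Lemma 5 and the Cauchy–Schwarz inequality give
$$a(I)\le Ch^4\bigl(e^{-sh/4}+e^{sh/4-ch^2}\bigr)\le\frac1{eC_0},$$
provided $h$ exceeds a constant $h_{**}$. Partition an interval $I$ of $n+1$ sites into such pieces. For $h_{**}\le h<n^{1/5}$ this yields $a(I)\le\exp(-n^{1/5}/3)$. For $h<h_{**}$, (S2) gives exponential decay of a fractional moment instead. Finally, with $\Lambda=[x-n,x+n]$,
$$G_\Lambda(x,x+n)=\bigl(1-G_\Lambda(x,x-1)T_x^*\bigr)G_{[x,x+n]}(x,x+n),$$
and similarly on the left. Now (S1) and Markov's inequality prove (7.5).

**Step 3: all energies at once.** This is a variant of the usual passage from fixed to variable energy; compare [Ch]. Let $n=\lfloor|x-y|/3\rfloor$. Let $B_x$ be the set of $E\in\mathcal K_n$ at which the polynomial
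$$\det(H_{[x-n,x+n]}-E)^2\,\bigl(b_x(E)-e^{-n^\gamma}\bigr)$$
is nonnegative. It contains the eigenvalues of that box in $\mathcal K_n$, and it is a union of at most $Cn$ closed intervals.

The sets $B_x$ and $B_y$ are independent. If they meet, an endpoint of an interval of one lies in the other. So (7.5) gives $\mathbb P(B_x\cap B_y\ne\emptyset)\le Cne^{-n^\gamma}$.

Suppose they are disjoint. Let $\psi$ be an eigenvector of $H_\Lambda$, for a large interval $\Lambda$, with eigenvalue in $\mathcal K_n$. If the eigenvalue is outside $B_x$, then
$$|\psi_x|\le Ce^{-n^\gamma/2}\bigl(|\psi_{x-n-1}|+|\psi_{x+n+1}|\bigr).$$
Otherwise the same bound holds at $y$. An orthonormal eigenbasis satisfies $\sum_\psi|\psi_w||\psi_{w'}|\le N$ for all $w,w'$. Hence $\|F(H_\Lambda)(x,y)\|\le Ce^{-n^\gamma/2}$ for all $|F|\le1$ supported in $\mathcal K_n$.

Let $\Lambda\uparrow\mathbb Z$ with $F$ continuous. This bounds the total variation, on the interior of $\mathcal K_n$, of the spectral measures of $H$ between $x$ and $y$. The bound therefore extends to Borel $F$ vanishing outside that interior. For large $|x-y|$, this covers every $F$ in the statement, restricted to the spectrum of $H$. ∎

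### The upper bound

Use (6.2) and the same marked heights. Split $e^{-it'E}$ into its restrictions to
$$|E|>e^{-\Gamma_1},\qquad e^{-\Gamma_2}<|E|\le e^{-\Gamma_1},\qquad|E|\le e^{-\Gamma_2}.$$
The first piece has negligible $\mathcal T_r$, by Proposition 8. The third has $\mathcal T_r\le n(\Gamma_2)=O(r^{-1-c})$.

The second piece is a band function $F$. Rows $y\notin J$ contribute negligibly to (6.3), again by Proposition 8. For the other rows, assertions 3 and 4 give, on $\mathcal G$,
$$1_JF(H)1_\Lambda\approx\sum_\beta R_\beta F(H)R_\beta1_\Lambda.$$
The diagonal entries of these $2\times2$ blocks do not contribute, because $\rho<r$. The off-diagonal entries involve only the odd part of $F$. So $|\langle v_\beta,F(H)u_\beta\rangle|\le\|\sin(t'H)u_\beta\|$, and likewise with $u_\beta$ and $v_\beta$ exchanged.

Average over time using (7.2), count as in part (b), and apply the triangle inequality with $\nu_t(r)\le1/(6r)$. Uniformly in $t$,
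$$p_t(r)\le\nu_t(r)+Cr^{-1-c}\qquad(r\ge1).\tag{7.7}$$
In particular $p_t(r)\le C/r$, so $m_q$ is bounded for $q<1$.

It remains to treat $r\ge r_t=(\ln t)^{2+\varepsilon}$. Choose $\kappa$ with $(2+\varepsilon)(\frac12-\kappa)>1$ and put $\Gamma=r^{1/2-\kappa}$. For large $t$ we have $\Gamma\ge2\ln t$, so $|e^{-it'E}-1|\le e^{-\Gamma/2}$ when $|E|\le e^{-\Gamma}$ and $t'\le t$. Subtracting $1$ does not change $\mathcal T_r$. Proposition 8, applied to the remaining energies, shows that $p_t(r)$ decays faster than any power of $r$ on this range, uniformly in $t$.

Integrating (7.7) up to $r_t$ and using (7.1) now gives $m_q(t)\le(1+o(1))\mu_q(t)$ for $q\ge1$. This completes the proof of Theorem 2. ∎

## References

[BAK] D. Bagrets, A. Altland, A. Kamenev, *Sinai diffusion at quasi-1D topological phase transitions*, Phys. Rev. Lett. 117 (2016), 196801.

[BF] A. Bovier, A. Faggionato, *Spectral analysis of Sinai's walk for small eigenvalues*, Ann. Probab. 36 (2008), 198–254.

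[BMF] P. W. Brouwer, C. Mudry, A. Furusaki, *Density of states in coupled chains with off-diagonal disorder*, Phys. Rev. Lett. 84 (2000), 2913.

[BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[CGH] O. Collin, G. Giacomin, Y. Hu, *Infinite disorder renormalization fixed point for the continuum random field Ising chain*, arXiv:2305.12413.

[Ch] V. Chulaevsky, *From fixed-energy localization analysis to dynamical localization: an elementary path*, J. Stat. Phys. 154 (2014), 1391–1429.

[DSS] J. De Moor, C. Sadel, H. Schulz-Baldes, *Footprint of a topological phase transition on the density of states*, arXiv:2303.09816.

[Dy] F. J. Dyson, *The dynamics of a disordered linear chain*, Phys. Rev. 92 (1953), 1331.

[F] D. S. Fisher, *Random antiferromagnetic quantum spin chains*, Phys. Rev. B 50 (1994), 3799.

[GS] G. M. Graf, J. Shapiro, *The bulk-edge correspondence for disordered chiral chains*, Commun. Math. Phys. 363 (2018), 829–846.

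[HVLM] J. A. Hoyos, A. P. Vieira, N. Laflorencie, E. Miranda, *Correlation amplitude and entanglement entropy in random spin chains*, arXiv:0704.0951.

[KV] M. Kotowski, B. Virág, *Dyson's spike for random Schroedinger operators and Novikov–Shubin invariants of groups*, Commun. Math. Phys. 352 (2017), 905–933.

[MPS] P. Müller, L. Pastur, R. Schulte, *How much delocalisation is needed for an enhanced area law of the entanglement entropy?*, arXiv:1903.05057.

[MS] D. Marković, H. Schulz-Baldes, *Logarithmic transport at topological phase transitions of one-dimensional chiral quantum systems*, arXiv:2609.28688.

[NP] J. Neveu, J. Pitman, *Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion*, Séminaire de Probabilités XXIII (1989), 239–247.

[PS] E. Prodan, H. Schulz-Baldes, *Bulk and Boundary Invariants for Complex Topological Insulators*, Springer, 2016.

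[RM] G. Refael, J. E. Moore, *Entanglement entropy of random quantum critical points in one dimension*, Phys. Rev. Lett. 93 (2004), 260602.

[Sh] J. Shapiro, *Incomplete localization for disordered chiral strips*, arXiv:2108.10978.
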